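\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\hC}{\widehat{\mathbb C}}
\newcommand{\HH}{\mathbb H}
\newcommand{\K}{\mathcal K}
\newcommand{\D}{\mathcal D}
\newcommand{\br}{\overline}
\DeclareMathOperator{\Cdim}{Confdim}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator*{\osc}{osc}

\begin{document}

\title{Quasisymmetric embeddings of planar sets into Kleinian limit sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Conformal dimension cannot decrease under a quasisymmetric embedding. We prove a converse for planar sets and limit sets of convex cocompact Kleinian groups: a compact, uniformly perfect subset of the plane embeds quasisymmetrically into every such limit set of larger conformal dimension. Consequently, of any two convex cocompact Kleinian groups with different conformal dimensions, one embeds quasi-isometrically into the other. No symmetry or Loewner property is assumed.

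We first find inside the limit set a Sierpi\'nski carpet carrying many functions that are constant on the peripheral disks and whose oscillations are controlled at the conjugate exponent. The embedding is then drawn along the level sets of these functions.
\end{abstract}

\maketitle

\section{Introduction}

The uniformization problem for a metric space asks for a map onto a model space that preserves the geometry. For Sierpi\'nski carpets in the plane there are good answers. Under natural assumptions, a carpet is quasisymmetric to a round carpet by a theorem of Bonk \cite{Bo}, and to a square carpet by a theorem of Ntalampekos \cite{Nt}. Both results were motivated by the Kapovich--Kleiner conjecture \cite{KK}, according to which a carpet that is the boundary of a hyperbolic group is quasisymmetric to a Kleinian limit set. That conjecture follows from Cannon's conjecture, a proof of which has recently appeared \cite{OAI}.

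Once the models are known, one would like to compare them with each other. The results in this direction are rigidity theorems. Two carpet limit sets of convex cocompact groups are quasisymmetric only if the groups are commensurable \cite{BKM}. No such limit set is quasisymmetric to the standard carpet \cite{BM}, or to the Julia set of a postcritically finite rational map \cite{BLM}; see \cite{Me14,Me26} for local versions. In this paper we ask instead when one of these spaces can be \emph{embedded} into another. For groups, the question is which Kleinian groups embed quasi-isometrically into which.

There is a classical obstruction. The \emph{(Ahlfors regular) conformal dimension} $\Cdim X$ of a compact, doubling, uniformly perfect metric space $X$ is the infimum of the dimensions of the Ahlfors regular spaces quasisymmetric to $X$. If $X$ embeds quasisymmetrically into $X'$, then $\Cdim X\le\Cdim X'$; see \cite{MT}.

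Much less is known about existence. Bonk and Kleiner \cite{BK} found quasiarcs in the boundary of each hyperbolic group that is not virtually free, and Mackay and Sisto \cite{MS} extended this to relatively hyperbolic groups. Mackay \cite{Ma} constructed Cantor families of arcs in connected boundaries without local cut points. These constructions produce thin sets of a special form, and they do not reach the threshold given by conformal dimension.

\subsection{Results}
Kleinian groups are non-elementary discrete groups of M\"obius transformations of $\hC$. Our main result is that, away from the threshold, there is no other obstruction.

\begin{theorem}\label{thm:main}
Let $\Lambda$ be the limit set of a convex cocompact Kleinian group, and let $X\subset\C$ be compact and uniformly perfect. If
\[
\Cdim X<\Cdim\Lambda,
\]
then there exists a quasisymmetric embedding $f\colon X\to\Lambda$.
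\end{theorem}

The set $X$ need not be connected or self-similar, and $\Lambda$ need not be a carpet.

\begin{corollary}\label{cor:groups}
Let $\Gamma_1,\Gamma_2$ be convex cocompact Kleinian groups whose limit sets $\Lambda_1,\Lambda_2$ have different conformal dimensions. Then $\Gamma_1$ embeds quasi-isometrically into $\Gamma_2$ if and only if $\Cdim\Lambda_1<\Cdim\Lambda_2$.
\end{corollary}

This applies to the fundamental groups of all compact hyperbolic $3$-manifolds with totally geodesic boundary and thus, by \cite{KK,OAI}, to all hyperbolic groups with carpet boundary. These groups are quasi-isometrically rigid, and yet a single number decides embeddings between them, except when the numbers agree.

\begin{corollary}\label{cor:qc}
Let $\Lambda$ be as in Theorem \ref{thm:main}, and let $X\subset\C$ be a Sierpi\'nski carpet whose peripheral circles are uniform quasicircles. If $\Cdim X<\Cdim\Lambda$, then a quasiconformal homeomorphism of $\hC$, possibly orientation-reversing, maps $X$ into $\Lambda$.
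\end{corollary}

We also obtain a description of conformal dimension as a supremum.

\begin{corollary}\label{cor:loewner}
Let $\Lambda$ be as in Theorem \ref{thm:main}, with $\Cdim\Lambda>1$. For each $q\in(1,\Cdim\Lambda)$ the set $\Lambda$ contains a quasisymmetric copy of an Ahlfors $q$-regular $q$-Loewner carpet. Hence $\Cdim\Lambda$ is the supremum of the dimensions of the Loewner carpets that embed into $\Lambda$.
\end{corollary}

The inequality in Theorem \ref{thm:main} has to be strict; for example, a tripod does not embed into a circle. We do not treat the case of equality. It includes Merenkov's question \cite{Me10} whether a carpet limit set can be embedded into a proper subset of itself.

\subsection{The method}
We give an informal account. Fix $\Cdim X<q<p<\Cdim\Lambda$ and let $s=p/(p-1)$. At each scale, $X$ is approximated by a plane graph. When the scale is multiplied by $\delta$, an edge is replaced by a network that has about $\delta^{-1}$ disjoint cross-sections, each with about $W=\delta^{1-q}$ strands.

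Suppose that the edge has been drawn in $\Lambda$, inside a tube made of $A$ roughly round cells. Suppose also that across the tube we have a function that is locally constant off $\Lambda$, and whose oscillation exceeds $\tau$ on only about $\tau^{-s}$ dyadic squares per cell. Its level sets give $W$ parallel tubes, each using about $W^{s-1}$ new cells per old cell. We stretch each cross-section over $\delta A$ old cells and draw the rest of the network in the short gaps in between. A new edge then uses at most
\[
C\delta W^{s-1}A+C(\delta)
\]
cells. Since $q<p$, this is at most $A$ if $\delta$ is small and $A$ is large, and the construction can be repeated indefinitely. The first half of the paper produces the required functions. They are found on a suitable carpet $Y\subset\Lambda$.

Several ideas come from earlier work. The use of level sets of a scalar function follows Rajala \cite{Ra} and Ntalampekos \cite{Nt}. The selection of extremal scales in Section \ref{sec:v} is in the spirit of Keith and Laakso \cite{KL}. For the exponent $2$ on a sphere, the passage from extremal scales to a scalar limit, and the comparison of magnifications with different punctures, appear in \cite{OAI}. The counting in Lemma \ref{lem:blowup} is a simple form of an idea of Benjamini and Schramm \cite{BeS}. The decomposition in Section \ref{sec:Y} is a dual version of the $\ell_p$-equivalence relation of Bourdon and Kleiner \cite{BoK}. The shortening of chains of arcs in Section \ref{sec:ribbons} is related to the constructions in \cite{Ma}.

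\subsection{Organization of the paper}
Section \ref{sec:prelim} contains preliminaries. In Section \ref{sec:v} we construct a function with the required oscillation bound in a small disk, and in Section \ref{sec:global} on the whole sphere. Section \ref{sec:dec} proves a finiteness theorem for invariant decompositions, which yields the carpet $Y$ in Section \ref{sec:Y}. Tubes in $Y$ are studied in Section \ref{sec:ribbons}, and the graphs approximating $X$ in Section \ref{sec:X}. The theorem and its corollaries are proved in Section \ref{sec:f}.

\section{Notation and preliminaries}\label{sec:prelim}

Distances are Euclidean unless they are called spherical. We write $A(x;r,R)$ for the annulus $\{r<|z-x|<R\}$ and $\osc_Ev=\sup_Ev-\inf_Ev$. A dyadic square $S$ has center $c_S$ and side length $\ell(S)$, and $3S$ is the concentric square with three times the side length. We use the upper half-space $\HH^3=\C\times(0,\infty)$ with base point $o=(0,1)$, and we identify $S$ with the point $(c_S,\ell(S))$. For squares and points of $\HH^3$, \emph{at bounded distance} refers to the hyperbolic metric. Constants $C,c>0$ may change from line to line.

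\subsection{Kleinian groups}
Theorem \ref{thm:main} is trivial if $\Lambda=\hC$. If $\Cdim X<1$, then $X$ is uniformly disconnected. It is then quasisymmetric to the limit set of any Schottky subgroup, by \cite[Proposition 15.11]{DS}. So we may assume that $\Lambda\neq\hC$ and $\Cdim\Lambda>1$. Passing to a subgroup of finite index and conjugating, we assume that the group $\Gamma$ is torsion-free and $\Lambda\subset B(0,1)$. Put $\Omega=\hC\setminus\Lambda$. We fix
\[
1<p<\Cdim\Lambda\qquad\text{and}\qquad s=p/(p-1).
\]
We use the following standard facts; see \cite{Mas} and \cite[Proposition 7.1]{Mo}.

\begin{enumerate}
\item[(K1)] If $r\le1$ and $\dist(z,\Lambda)\le Rr$, then some $\gamma\in\Gamma$ moves $(z,r)$ to within distance $C(R)$ of $o$. Equivalently, the map $\zeta\mapsto\gamma(z+r\zeta)$ lies in a compact set of M\"obius transformations. We call $\gamma$ an \emph{expansion} at $(z,r)$. Expansions at points at bounded distance differ by an element of a finite set.
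\item[(K2)] Each disk $B(z,r)$ contains a point at distance at least $cr$ from $\Lambda$. We choose one and call it the \emph{marker} of $(z,r)$.
\item[(K3)] Finitely generated subgroups of $\Gamma$ have quasiconvex orbits (Thurston).
\item[(K4)] Each simply connected component of $\Omega$ is a Jordan region, and only finitely many of these have spherical diameter larger than a given number.
\item[(K5)] The stabilizer of a point of $\hC$ is trivial or generated by a loxodromic element.
\end{enumerate}

An expansion at $(z,r)$, or at a point at bounded distance, sends the marker of $(z,r)$ into a component of $\Omega$ that contains a spherical disk of definite radius. Thus this component belongs to a finite list.

\subsection{Modulus}
Let $x\in\Lambda$, let $r\le 1$ be a power of $2$, and let $k\ge0$. A \emph{chain} is a finite sequence of closed dyadic squares of side $2^{-k}r$ that meet $\Lambda$, in which consecutive squares intersect. Let $\mathcal C_k(x,r)$ be the family of chains that meet both $\br B(x,r)$ and $\C\setminus B(x,2r)$. A weight $\rho\ge0$ on the squares is \emph{admissible} if its sum over the set of squares of each such chain is at least $1$. The modulus of $\mathcal C_k(x,r)$ is the minimum of $\sum\rho(S)^p$ over admissible weights. Let $M_k<\infty$ be the supremum of these moduli over $x$ and $r$.

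\begin{theorem}[Carrasco Piaggio \cite{Ca}]\label{thm:carrasco}
Since $p<\Cdim\Lambda$, we have $\limsup_{k\to\infty}M_k>0$.
\end{theorem}

The result of \cite{Ca}, also obtained by Keith and Kleiner, identifies the conformal dimension of a compact, doubling, uniformly perfect space with the critical exponent of these moduli. It is stated for chains of balls. Such a chain gives a chain of squares of comparable size, and this changes the modulus by a bounded factor and $k$ by a bounded amount.

\subsection{The class $\D_s$}
For a real function $v$ on a set $U$, let $N_v(\tau)$ be the number of dyadic squares $S$ with $\ell(S)\le1$, $3S\subset U$, and $\osc_{3S}v>\tau$. We consider the condition
\begin{equation}\label{eq:weak}
v\text{ is locally constant on }U\cap\Omega,\quad\text{and}\quad N_v(\tau)\le C\tau^{-s}\ \text{ for }0<\tau\le1.
\end{equation}

\begin{definition}
We denote by $\D_s(\Lambda)$ the set of continuous functions on $\hC$ that satisfy \eqref{eq:weak} for some $C$.
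\end{definition}

This is a vector space that contains the constants and is closed under maxima and minima. Only squares with $3S\cap\Lambda\ne\emptyset$ are counted, and each element of $\Gamma$ is bi-Lipschitz near $\Lambda$. Hence $\D_s(\Lambda)$ is invariant under $\Gamma$.

\section{The function $v$}\label{sec:v}

A continuous function on a disk $U$ is \emph{monotone} if $\osc_Bv=\osc_{\partial B}v$ for each closed disk $B\subset U$.

\begin{prop}\label{prop:local}
There exist a disk $U\subset\C$ and a non-constant, continuous, monotone function $v$ on $U$ that satisfies \eqref{eq:weak}.
\end{prop}

The function will be the probability that a random curve passes below a given point.

\begin{proof}
\textbf{Step 1: a random chain.} There are arbitrarily large $k$ with $M_l\le CM_k$ for all $l\le k$. This follows from Theorem \ref{thm:carrasco} if the sequence is bounded; otherwise we take the indices of its successive records. For such a $k$, choose a family $\mathcal C_k(x_k,r_k)$ of modulus $m\ge M_k/2$. We rescale so that $x_k=0$ and $r_k=1$, and denote by $\Lambda_k$ the rescaled limit set. Every chain in the family now has diameter at least $1$.

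By finite-dimensional convex duality, there is a probability measure $\mu$ on the family such that the probabilities $\theta(S)$ that a chain contains $S$ satisfy $\sum\theta(S)^s=m^{1-s}$. Let $\nu$ be the probability measure with mass $m^{s-1}\theta(S)^s$ at $c_S$. We write $\mu[E]$ for the probability that the chain meets a set $E$.

Let $y\in\Lambda_k$, and let $t$ be a power of $2$ with $2^{6-k}\le t\le1/8$. A chain meeting $\br B(y,t)$ leaves $B(y,2t)$. The chains with these two properties have modulus at most $M_l$ for some $l\le k$, and the extremal weight vanishes on squares with center outside $A(y;t/2,3t)$. We integrate the admissibility inequality against $\mu$ and apply H\"older's inequality. Since $M_l\le Cm$, the result is
\begin{equation}\label{eq:annulus}
\mu[\br B(y,t)]^s\le C\nu(A(y;t/2,3t)).
\end{equation}

\textbf{Step 2: counting.} We claim that
\begin{equation}\label{eq:count}
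\#\{S:2^{10-k}\le\ell(S)\le2^{-10},\ \mu[3S]>\tau\}\le C\tau^{-s}.
\end{equation}
For such a square, $3S\subset\br B(y,t)$ for some $y\in\Lambda_k$ and $t=8\ell(S)$. By \eqref{eq:annulus}, both $A(y;t/2,3t)$ and $A(y;8t,48t)$ have $\nu$-measure at least $c\tau^s$.

There are finitely many translates of the dyadic grid such that each small disk lies in a square of comparable size from one of them. Thus the two annuli lie in one such square. This square has two disjoint descendants, a bounded number of generations below it, of measure at least $c'\tau^s$.

In each grid, the half-open squares of side at least $2^{-k}$ and of measure at least $c'\tau^s$ form a forest. We have shown that $S$ is at bounded distance from a vertex with two or more children in one of these forests. There are fewer such vertices than leaves. The leaves are disjoint, so there are at most $1/(c'\tau^s)$ of them. This proves \eqref{eq:count}.

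\textbf{Step 3: the limit.} Each chain contains a path that starts in $\br B(0,1)$ and has diameter at least $1$. Such a path crosses, between the long sides, one of boundedly many fixed rectangles of size $\frac1{20}\times\frac3{20}$. Along a subsequence, one fixed rectangle is crossed with probability at least $c$; say its long sides are vertical. Let $V$ be the open vertical strip between them.

For each chain that crosses the rectangle, choose a crossing path. For $z\in V$, let $v_k(z)$ be the measure of the set of these chains whose path contains $z$ or separates it from the lower end of $V$. Then $v_k=0$ below the rectangle and $v_k\ge c$ above it. Moreover, $\osc_Ev_k\le\mu[E]$ for every connected $E\subset V$.

If $\mu[3S]>\tau$, then the same holds for all ancestors of $S$. Hence \eqref{eq:count} bounds the generation of $S$ in terms of $\tau$ alone, once $k$ is large. By the proof of the Arzel\`a--Ascoli theorem, a subsequence of $v_k$ converges locally uniformly to a continuous, non-constant function $v$, and $N_v(\tau)\le C\tau^{-s}$.

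By (K1), we may assume that $\Lambda_k$ converges to a M\"obius image of $\Lambda$. The function $v$ is locally constant off this image. After a M\"obius transformation we obtain a function satisfying \eqref{eq:weak} on a closed disk $\br U$, which we may choose so that $v$ is not constant on $\partial U$.

\textbf{Step 4: monotonicity.} We apply Lebesgue's straightening. Consider the continuous functions on $\br U$ that agree with $v$ on $\partial U$ and whose oscillation on each continuum is at most that of $v$. They form a compact set, and all of them satisfy \eqref{eq:weak}. Replace $v$ by one that minimizes $\sum2^{-i}\osc_{B_i}$, where the $B_i$ enumerate the closed rational disks in $U$.

Suppose that a component of $\{v>t\}$ or of $\{v<t\}$ were compactly contained in $U$. Replacing $v$ by $t$ on it would increase no oscillation on a continuum and would decrease the sum. So there is no such component, and $v$ is monotone.
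\end{proof}

\section{A function on the whole sphere}\label{sec:global}

The goal of this section is the following statement.

\begin{prop}\label{prop:global}
The class $\D_s(\Lambda)$ contains a non-constant function.
\end{prop}

We cannot use a cutoff function, since none is known to be locally constant on $\Omega$. Instead, we magnify $v$ until it is defined outside a tiny disk. We then take two translates, each of which is nearly constant where the other one is undefined.

\begin{lemma}\label{lem:blowup}
There exist $g_k\in\Gamma$, real numbers $a_k,b_k$, a finite set $P\subset\hC$, and $\xi\in P$ with the following properties. The sets $\hC\setminus g_k(U)$ shrink to $\xi$, and the functions $w_k=a_k\,v\circ g_k^{-1}+b_k$ converge locally uniformly on $\hC\setminus P$ to a non-constant function $w$.
\end{lemma}

\begin{proof}
Write $U=B(z_0,t_0)$ and $U_k=B(z_0,t_0-1/k)$. Let $T_k$ be the set of dyadic squares with $3S\subset U_k$ and $\osc_{3S}v>2^{-k}$. For large $k$ we have
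\[
c2^k\le\#T_k\le C2^{sk}.
\]
For the lower bound, take a segment in $U$ on which $v$ is not constant. Cover it by maximal dyadic squares that have side less than a small constant and satisfy $\osc_{3S}v\le2^{-k}$. At least $c2^k$ squares are needed, and all but boundedly many have their parent in $T_k$.

Since $2^{-(s+1)k}\#T_k\to0$, there are arbitrarily large $k$ with
\begin{equation}\label{eq:growth}
\#T_{k+i}\le2^{(s+1)i}\#T_k\quad\text{for all }i\ge0.
\end{equation}

We call $S\in T_j$ an \emph{$m$-fork} if two of its children each start a descending path of $m$ squares in $T_j$. The squares that start such a path form a forest, and the paths starting at its leaves are disjoint. Hence there are at most $\#T_j/m$ such forks.

By \eqref{eq:growth}, for $i,R\ge1$ we can choose $m(i,R)$, independent of $k$, so that the proportion of squares of $T_k$ within distance $R$ of an $m(i,R)$-fork of $T_{k+i}$ is less than $2^{-i-R-1}$. Also, at most $Ck^6$ squares of $T_k$ have side at least $k^{-3}$. So there is $S_k\in T_k$, with center $z_k$ and side $r_k<k^{-3}$, that is not within distance $R$ of an $m(i,R)$-fork of $T_{k+i}$ for any $i$ and $R$.

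Put $u_k(\zeta)=2^kv(z_k+r_k\zeta)$. The point $z_k+r_k\zeta$ lies in $U_{k+1}$ for $|\zeta|\le k/4$. Pass to a subsequence along which the oscillation of $u_k$ on each rational disk converges in $[0,\infty]$. We call $\zeta$ \emph{singular} if these limits have a positive lower bound over the disks containing $\zeta$.

We claim that there are at most four singular points. Suppose that $\zeta_1,\dots,\zeta_5$ are singular, and let $2^{-i}$ be less than all five lower bounds. For each $\varepsilon>0$ and all large $k$, every dyadic square that contains one of the points $z_k+r_k\zeta_j$ and has side between $\varepsilon r_k$ and $r_k/\varepsilon$ belongs to $T_{k+i}$. The five points lie in four dyadic squares of side comparable to $r_k$, so two of them lie in the same one. The smallest dyadic square containing these two is at bounded distance from $S_k$. For each $m$, it is an $m$-fork of $T_{k+i}$ when $k$ is large. This contradicts the choice of $S_k$.

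After adding constants, a subsequence of $u_k$ therefore converges locally uniformly off the singular points. By monotonicity, $u_k$ has oscillation at least $1$ on each large circle about $0$, so the limit is not constant. Finally, $3S_k$ meets $\Lambda$. Let $g_k$ be an expansion at $S_k$. We may assume that $g_k(z_k+r_k\zeta)$ converges to a M\"obius transformation $M(\zeta)$. We set $\xi=M(\infty)$, and let $P$ consist of $\xi$ and the images of the singular points.
\end{proof}

The function $w$ has a single value on each component of $\Omega$, once $P$ is removed.

\begin{lemma}\label{lem:three}
There exist components $\Omega_1,\Omega_2,\Omega_3$ of $\Omega$ and elements $h,h'\in\Gamma$ such that $h^{-1}(P)\cap h'^{-1}(P)=\emptyset$, and each of $w\circ h$ and $w\circ h'$ takes three distinct values on $\Omega_1,\Omega_2,\Omega_3$.
\end{lemma}

\begin{proof}
Enlarge $P$ to a finite set $P^+$ by adding the fixed points of the non-trivial stabilizers of its points. Choose a segment $J=[a,b]\subset\C\setminus P^+$ with $w(a)<w(b)$, and a number $t\in(w(a),w(b))$ that is not a value of $w$ on $\Omega$.

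For small $\varepsilon$, triangulate $J\times(0,\varepsilon]\subset\HH^3$ by triangles of hyperbolic diameter at most $1$, so that each rectangle $J\times[2^{-n}\varepsilon,\varepsilon]$ is a finite subcomplex. Label each vertex by the value of $w$ at its marker. We claim that some triangle has three distinct labels.

Suppose not, and call an edge \emph{crossing} if its labels lie on different sides of $t$. A triangle with a crossing edge has exactly two of them, and they carry the same pair of labels. The vertical sides of each rectangle have no crossing edges, and the top side has an odd number. Following crossing edges through adjacent triangles, we find one on the top side with the same labels as one on the bottom side. For large $n$ this contradicts the continuity of $w$.

The markers of a triangle with distinct labels lie in distinct components of $\Omega$, so (K1) applies at its vertices. Let $\varepsilon\to0$ and recall the finite list of components from Section \ref{sec:prelim}. We obtain fixed components $\Omega_1,\Omega_2,\Omega_3$ and elements $h_n\in\Gamma$ such that $w\circ h_n$ has distinct values on these components and $h_n(o)$ converges to a point of $J$.

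Put $h=h_1$. For $y\in h^{-1}(P)$ and $y'\in P$, the elements sending $y$ to $y'$ form a coset of the stabilizer of $y'$, if there are any. By (K5), the images of $o$ under this coset accumulate only in $P^+$. Hence we can take $h'=h_n$ for large $n$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:global}]
Put $\xi_1=h^{-1}(\xi)$ and $\xi_2=h'^{-1}(\xi)$. The values $a=w(h(\xi_2))$ and $a'=w(h'(\xi_1))$ are defined. On one of the three components we have both $w\circ h\ne a$ and $w\circ h'\neq a'$. Choose a point $z$ in that component at which both functions are defined, and $\varepsilon>0$ less than both differences.

Choose small disjoint closed spherical disks $V_1,V_2$, centered at $\xi_1,\xi_2$ and not containing $z$, such that
\[
|w\circ h-a|<\varepsilon\ \text{ on }V_2,\qquad |w\circ h'-a'|<\varepsilon\ \text{ on }V_1.
\]
For large $k$ the same inequalities hold for $w_k$, and $w_k\circ h$ and $w_k\circ h'$ are defined near the closure of $\hC\setminus(V_1\cup V_2)$. On that set we put
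\[
\Phi=\max\bigl\{0,\ \min\{|w_k\circ h-a|,\,|w_k\circ h'-a'|\}-\varepsilon\bigr\}.
\]
This function vanishes near $\partial V_1\cup\partial V_2$, and we extend it by $0$. It inherits \eqref{eq:weak} from $v$, and $\Phi(z)>0$ for large $k$.
\end{proof}

\section{Invariant decompositions of the sphere}\label{sec:dec}

Let $\K$ be a $\Gamma$-invariant partition of $\hC$ into continua whose associated equivalence relation is closed. Assume that each component of $\Omega$ is contained in an element of $\K$. Then $\partial K\subset\Lambda$ for each $K\in\K$. We give the compact quotient space $\K$ a metric $d_\K$. Let $\K_a$ be the closed subset of elements of spherical diameter at least $a$.

\begin{theorem}\label{thm:null}
The set $\K_a$ is finite for each $a>0$.
\end{theorem}

We say that $K\in\K$ \emph{splits} a triple of points if no component of $\hC\setminus K$ contains two of them. At most one element splits a given triple. Indeed, suppose that $K$ does and $K'\neq K$. Then $K'$ lies in a component $O$ of $\hC\setminus K$, and two of the points lie in the connected set $\hC\setminus O$, which is disjoint from $K'$. For points of $\Omega$, splitting depends only on the components of $\Omega$ that contain them.

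The main step is the next lemma. Two nearby large elements divide a strip into three regions, and these regions meet along a curve in $\HH^3$. Along this curve one element splits triples of markers, and (K3) confines that element to a finite set.

\begin{lemma}\label{lem:acc}
The set $\K_a$ has finitely many accumulation points.
\end{lemma}

\begin{proof}
Let $K_n\in\K_a$ be distinct elements converging to $K_*$. We may assume that $\infty\notin K_n$. The boundary of the unbounded component of $\C\setminus K_n$ is a continuum in $K_n\cap\Lambda$ with the same diameter as $K_n$. After rotating and passing to a subsequence, it contains a continuum $C_n$ that lies in a fixed closed vertical strip of width $b=b(a)$ and joins its two sides.

Any two of these continua are separated by an arc crossing the strip, so they are linearly ordered. We pass to a monotone subsequence, say increasing, and let $\beta_n$ be a crossing arc between $C_n$ and $C_{n+1}$.

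\textbf{Step 1: a coloring.} For given $n$, call a point of the strip \emph{low} if it can be joined to the lower end of the strip by a path in the strip that avoids $C_n$. Call it \emph{high} if it can be joined in the same way to the upper end avoiding $C_{n+1}$, and \emph{middle} otherwise. Low points lie below $\beta_n$ and high points lie above it. We note three properties.
\begin{itemize}
\item A path in the strip between points of different colors meets $C_n\cup C_{n+1}$.
\item A path in the strip from a low point to a high point meets both continua.
\item Middle points lie between $\beta_{n-1}$ and $\beta_{n+1}$, so a given point is middle for only finitely many $n$.
\end{itemize}

Let $\Pi$ be the part of the middle half of the strip where $|\operatorname{Im}z|\le2$. For small $\varepsilon$, triangulate $\Pi\times(0,\varepsilon]\subset\HH^3$ by simplices of hyperbolic diameter at most $1$, so that the boxes $\Pi\times[2^{-j}\varepsilon,\varepsilon]$ are finite subcomplexes. Give each vertex the color of its marker. Choose $n$ so large that no vertex of height $\varepsilon$ is middle. Then choose a box so deep that no edge of its bottom face joins a low vertex to a high vertex.

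The top and bottom faces of the box contain no triangle with three colors. Neither do the faces $\operatorname{Im}z=\pm2$, which have one color each. The boundary of the left face has an odd number of edges from low to high. So the left face has an odd number of three-colored triangles, as in Sperner's lemma. Each tetrahedron has either no three-colored face or two. Hence there is a sequence of three-colored triangles $\Delta_0,\dots,\Delta_N$ from the left face to the right face in which consecutive triangles belong to a common tetrahedron. Since $C_n\cup C_{n+1}\subset\Lambda$, there is an expansion $\gamma_j$ at a vertex of each $\Delta_j$.

\textbf{Step 2: one element splits the markers of all $\Delta_j$.} By uniqueness, it suffices to show that for small $\varepsilon$ some element splits both three-colored faces of a given tetrahedron.

Suppose that this fails for a sequence of tetrahedra with vertices near $(z,r)$, where $r\to0$. Apply expansions $\gamma$ at these points and pass to a subsequence. The images of $\hC\setminus B(z,b/8)$ shrink to a point, which lies in some $K\in\K$. Both $K_n$ and $K_{n+1}$ leave $B(z,b/8)$. Since the relation is closed, their images eventually lie in any given neighborhood of $K$.

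The images of the four markers converge to points of $\Omega$, so they eventually stay in fixed components of $\Omega$. Suppose that two of them have different colors and lie in the same component of $\hC\setminus K$. Then they can be joined by paths in a fixed compact set disjoint from $K$. The preimages of these paths eventually lie in $B(z,b/8)$ and avoid $C_n\cup C_{n+1}$, which is impossible. Thus $\gamma^{-1}(K)$ eventually splits both faces, a contradiction.

Let $K'$ be the element that splits the markers of all $\Delta_j$.

\textbf{Step 3: $K'$ lies in a finite set depending only on $a$.} The expansion $\gamma_j$ sends the markers of $\Delta_j$ into components of $\Omega$ from a finite list. Therefore $\gamma_j(K')$ lies in a fixed finite set $\mathcal S\subset\K$. Also, $\gamma_j\gamma_{j+1}^{-1}$ lies in a fixed finite symmetric set $F\subset\Gamma$.

Consider the graph whose vertices are the pairs $(K,g)\in\K\times\Gamma$ with $g^{-1}(K)\in\mathcal S$, where $(K,g)$ and $(K,g')$ are adjacent if $g^{-1}g'\in F$. The group $\Gamma$ acts freely on this graph with finite quotient. Hence there are finitely many orbits of components. The stabilizer of each component acts cocompactly on it, and so is finitely generated. By (K3), the images of the components under $(K,g)\mapsto g(o)$ are uniformly quasiconvex.

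The pairs $(K',\gamma_j^{-1})$ lie in one component. The geodesic from $\Delta_0$ to $\Delta_N$ passes within distance $C(a)$ of $o$. So this component contains a pair $(K',g)$ with $g(o)$ within distance $C'(a)$ of $o$. As $K'\in g\mathcal S$, the claim follows.

Finally, the segment between two markers of $\Delta_0$ meets both $K'$ and $K_n\cup K_{n+1}$. Let $\varepsilon\to0$ and $n\to\infty$ along a sequence on which $K'$ is constant. We obtain $K'=K_*$, so $K_*$ lies in the finite set of Step 3.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:null}]
Suppose that $K_*$ is an accumulation point of $\K_a$. If $K\in\K_a$ is close to $K_*$, then two well-separated points of $K$ are close to two points of $K_*$. By the invariance of cross-ratios, the spherical distance between $\gamma(K)$ and $\gamma(K_*)$ is small, uniformly in $\gamma\in\Gamma$. Thus for each $\varepsilon>0$ there is $K\in\K_a\setminus\{K_*\}$ with
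\begin{equation}\label{eq:close}
d_\K(\gamma(K),\gamma(K_*))<\varepsilon\quad\text{for all }\gamma\in\Gamma.
\end{equation}

Fix $x\in\partial K$. Let $\gamma_0$ be the identity, and let $\gamma_j$ be an expansion at $(x,2^{-j})$ for $j\ge1$. There are $a'\in(0,a]$ and a finite set $F\subset\Gamma$, independent of $\varepsilon$, such that $\gamma_j(K)\in\K_{a'}$ and $\gamma_{j+1}\gamma_j^{-1}\in F$ for all $j$.

Let $\mathcal A$ be the finite set of accumulation points of $\K_{a'}$. We take $\varepsilon$ so small that an element of the finite set $F\mathcal A$ lies in $\mathcal A$ whenever it is within distance $\varepsilon$ of a different element of $\K_{a'}$. By \eqref{eq:close} and induction, $\gamma_j(K_*)\in\mathcal A\subset\K_{a'}$ for all $j$. On the other hand, $x\notin K_*$, so the spherical diameter of $\gamma_j(K_*)$ tends to $0$. This is a contradiction.
\end{proof}

\section{The carpet $Y$}\label{sec:Y}

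For a Sierpi\'nski carpet $Y\subset\C$, let $\pi\colon\hC\to\Sigma$ be the quotient map that collapses the closure of each peripheral disk to a point. By Moore's theorem, $\Sigma$ is a $2$-sphere. Functions in $\D_s(Y)$ can be regarded as functions on $\Sigma$.

\begin{prop}\label{prop:Y}
There is a convex cocompact subgroup of $\Gamma$ whose limit set $Y$ is a Sierpi\'nski carpet and such that $\D_s(Y)$ separates the points of $\Sigma$.
\end{prop}

\begin{proof}
Call two points equivalent if every function in $\D_s(\Lambda)$ has the same value at both, and let $\K$ be the set of classes. The relation is closed and invariant. By Proposition \ref{prop:global}, there is more than one class.

Each class $K$ is connected. Otherwise, cover it by two open sets that meet $K$ and have disjoint closures. By compactness and the lattice operations, some function in $\D_s(\Lambda)$ equals $1$ on $K$ and has compact support in the union of these sets. Setting it equal to $0$ on one of them gives a function in $\D_s(\Lambda)$ that is not constant on $K$. Thus Theorem \ref{thm:null} applies.

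Let $K$ be a class with more than one point. Each point of a geodesic with endpoints in $K\cap\Lambda$ is moved near $o$ by some $\gamma\in\Gamma$, and then $\gamma(K)$ lies in a fixed finite set $\K_a$. So the stabilizer of $K$ acts cocompactly on the union of these geodesics. It is therefore convex cocompact, with limit set $K\cap\Lambda$. The components of $\hC\setminus K$ are simply connected components of its domain of discontinuity. Let $\mathcal U$ be the family of these components, for all such $K$. By (K4) and Theorem \ref{thm:null}, they are Jordan regions, and only finitely many have a boundary of diameter larger than a given number.

Fix $O\in\mathcal U$, a component of $\hC\setminus K_0$. For each non-trivial class $K\subset O$, let $\widehat K$ be the complement of the component of $\hC\setminus K$ that contains $K_0$. These closed Jordan regions are pairwise nested or disjoint. By the preceding paragraph, each is contained in a maximal one. Let $D_1,D_2,\dots$ be the interiors of the maximal regions, and put $D_0=\hC\setminus\br O$ and
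\[
Y=Y(O)=\hC\setminus\bigcup_{i\ge0}D_i.
\]
Each component of $\Omega$ lies in some $D_i$, so $Y\subset\Lambda$ and $Y$ has empty interior. The closures $\br D_i$ are disjoint and their diameters tend to $0$. Hence $Y$ is a Sierpi\'nski carpet \cite{Wh}.

Every non-trivial class lies in some $\br D_j$, and each $\hC\setminus\br D_j$ belongs to $\mathcal U$. It follows that $Y=Y(\hC\setminus\br D_i)$ for every $i$. In particular, each translate $\gamma(Y)$ is determined by its outer peripheral circle, which has the same diameter as $\gamma(Y)$. So only finitely many translates have diameter larger than a given number. As above, the stabilizer of $Y$ is convex cocompact with limit set $Y$.

A function $u\in\D_s(\Lambda)$ is constant on each $\partial D_i$. Redefine it on $D_i$ to be this constant. This does not increase its oscillation on any square, so the new function lies in $\D_s(Y)$. Points of $Y$ with distinct images in $\Sigma$ lie in distinct classes. Hence these functions separate the points of $\Sigma$.
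\end{proof}

From now on we replace $\Gamma$ by this subgroup and $\Lambda$ by $Y$. By compactness, for any two disjoint closed subsets of $\Sigma$ there is a function in $\D_s(Y)$ with values in $[0,1]$ that equals $0$ on the first set and $1$ on the second. Let $Y^\circ$ be the set of points of $Y$ that lie on no peripheral circle. The map $\pi$ identifies $Y^\circ$ with the complement of a countable subset of $\Sigma$. If $E\subset\Sigma$ is a continuum, then so is $\pi^{-1}(E)\cap Y$. We fix an orientation of $\Sigma$.

\section{Ribbons}\label{sec:ribbons}

In this section, constants and finite lists depend only on $\Gamma$ and $s$, unless another parameter is displayed. Fix an expansion $\gamma_S$ at each closed dyadic square $S$ with $\ell(S)\le1$ that meets $Y$. Objects attached to such squares have \emph{finite type} if their images under the corresponding maps $\gamma_S$ belong to a finite list.

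\subsection{Standard arcs}
The set $\gamma_S(3S)$ contains a spherical disk of definite radius centered on $Y$. So we can choose points $x_S\in3S\cap Y^\circ$ of finite type.

Suppose that $S$ and $S'$ intersect and that the ratio of their sides is at most $4$. The pair $\gamma_S(x_S),\gamma_S(x_{S'})$ then belongs to a finite list. For each pair of distinct points in the list, fix a Jordan curve in $Y^\circ$ through both. The two points have a definite spherical distance from $\gamma_S(\infty)$, and hence so does one of the two arcs between them. We call its preimage the \emph{standard arc} from $x_S$ to $x_{S'}$; it is a point if $x_S=x_{S'}$. Standard arcs have finite type and lie in $B(c_S,\lambda\ell(S))$, for a constant $\lambda\ge1$.

Put $\eta=1/(100\lambda)$. A \emph{scale function} is an $\eta$-Lipschitz function $r\colon\C\to(0,1]$. A dyadic square is \emph{adapted} to $r$ if $r(c_S)/4\le\ell(S)\le r(c_S)$. The adapted squares cover $\C$, and intersecting ones have side ratio at most $4$.

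\subsection{Tame ribbons}
Our graphs are finite and simple, and all their vertices have valence $2$ or $3$. An embedding in an oriented surface gives a cyclic order of the edges at each vertex.

A \emph{ribbon} $R$ over such a graph is an oriented surface built as follows. We take a regular hexagon of side $1$ for each vertex and a row of $n_e$ unit squares for each edge $e$. The rows are attached to non-adjacent sides of the hexagons, in the given cyclic orders. The closed hexagons and squares are the \emph{cells} of $R$, and $R$ carries its path metric. For an embedding $\varphi\colon R\to\Sigma$ and a set $E\subset R$ we write $E^*=\pi^{-1}(\varphi(E))$.

\begin{definition}
Let $\varphi$ be an orientation-preserving embedding and $r$ a scale function. The triple $(R,\varphi,r)$ is \emph{tame} if the following hold.
\begin{enumerate}
\item[(T1)] Each cell $P$ is attached to an adapted square $S$ meeting $Y$, with $P^*\subset B(c_S,2\lambda\ell(S))$, and the maps $\varphi|_P$ have finite type.
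\item[(T2)] If $P$ and $P'$ are disjoint cells, then $|z-z'|\ge4c_0r(z)$ for $z\in P^*$ and $z'\in P'^*$.
\end{enumerate}
The finite list and the constant $c_0\in(0,1/2)$ are those produced in Lemma \ref{lem:tame} below.
\end{definition}

By (T1), the restriction of $\varphi$ to the union of a cell and its neighbors also has finite type. Together with (T2) and compactness, this gives for each $\varepsilon>0$ a number $\kappa(\varepsilon)>0$ such that for $a,b\in R$ and $z\in\{a\}^*$:
\begin{align}
\dist_R(a,b)\ge\varepsilon&\implies\dist(z,\{b\}^*)\ge\kappa(\varepsilon)r(z),\label{eq:sep}\\
\dist_R(a,\partial R)\ge\varepsilon&\implies B(z,\kappa(\varepsilon)r(z))\subset R^*.\label{eq:inside}
\end{align}

Let $G\subset\Sigma$ be an embedded graph. We divide it into \emph{parts}: disjoint closed stars $E_a$ about the vertices $a$, and the remaining closed arcs $E_e$ of the edges $e$. For a part $E$ and a scale function $r$ we put
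\[
C(E)=\pi^{-1}(E)\cap Y,\qquad\mathcal N(E)=\bigcup_{z\in C(E)}B(z,4\lambda r(z)).
\]
The next lemma replaces an arbitrary drawing by a tame one. Its constants do not depend on how distorted the drawing is.

\begin{lemma}\label{lem:tame}
Suppose that for all disjoint parts $E$ and $E'$,
\begin{equation}\label{eq:private}
|z-z'|>10\lambda r(z)\quad\text{for }z\in C(E),\ z'\in C(E').
\end{equation}
Then there are a graph $G^\sharp\subset Y^\circ$ isomorphic to $G$ and a tame ribbon $(R,\varphi,r)$ over $G^\sharp$ with the following properties.
\begin{enumerate}
\item[(a)] A vertex $a$ of $G^\sharp$ lies in $\mathcal N(E_a)$. An edge $e=ab$ consists of consecutive arcs in $\mathcal N(E_a)$, $\mathcal N(E_e)$, and $\mathcal N(E_b)$, of which the first and the last may be points. For the corresponding cells $P$, the sets $P^*$ lie in the same neighborhoods.
\item[(b)] The length $n_e$ is at most $C$ times the number of adapted squares that meet $C(E_a)\cup C(E_e)\cup C(E_b)$.
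\end{enumerate}
\end{lemma}

\begin{proof}
Let $H(E)$ be the union of the standard arcs of all pairs of intersecting adapted squares that meet $C(E)$. This is a connected subset of $\mathcal N(E)$. By \eqref{eq:private}, the sets $H(E)$ and $H(E')$ meet exactly when $E$ and $E'$ do.

For an edge $e=ab$, choose a shortest chain of standard arcs $\beta_1,\dots,\beta_m$ of $H(E_e)$ joining $\beta_0=H(E_a)$ to $\beta_{m+1}=H(E_b)$. Only consecutive sets $\beta_i$ intersect. Take a minimal subarc of $\beta_1$ joining $\beta_0$ to $\beta_2$. From its endpoint follow $\beta_2$ until it first meets $\beta_3$, and continue in this way. We obtain an arc that meets $H(E_a)\cup H(E_b)$ only at its endpoints.

We use the same procedure inside each $H(E_a)$. First we join two of the endpoints that lie there. Then we join the third endpoint, if there is one and it is not already on the resulting arc, to that arc. This gives the graph $G^\sharp$. It is a union of subarcs of standard arcs, which we call \emph{pieces}. The number of pieces in an edge satisfies the bound in (b).

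The pieces have finite type. Indeed, near a given standard arc only boundedly many standard arcs of adapted squares occur, and their configuration has finite type. For each configuration, the compact sets $\beta_{i-1}$ and $\beta_{i+1}$ are disjoint. So only finitely many components of $\beta_i\setminus\beta_{i+1}$ meet $\beta_{i-1}$, and only finitely many minimal subarcs of $\beta_i$ join these two sets. This leaves finitely many possibilities for the endpoints of the pieces. The same reasoning applies to the two further uses of the procedure. Thus the portion of $G^\sharp$ within any fixed multiple of $r$ of a piece has finite type.

We now thicken $G^\sharp$ in $\Sigma$, using the Schoenflies theorem. Around each endpoint of a piece we choose a small closed disk that meets the graph in a star. Around the rest of each piece we choose a thin rectangle joining the two disks. We parametrize the disks at the vertices by hexagons, and the other disks and the rectangles by squares, compatibly along common sides.

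At each of these stages we make one choice for each of the finitely many local configurations. The choices are so small and thin that only the required intersections occur. Their preimages in $\hC$ are then close to $G^\sharp$, because $G^\sharp\subset Y^\circ$. This gives (T1) and (a). If $P^*$ and $P'^*$ come within distance $r$ of each other, then the pair has finite type. This gives (T2).
\end{proof}

\begin{remark}\label{rem:order}
The cyclic orders of $G^\sharp$ and $G$ agree if $r$ is small near the vertices. To be precise, suppose that in an oriented chart about $a$ the graph $G$ consists of three radii of $B(0,3)$, and $E_a$ is their intersection with $\br B(0,1)$. Suppose that $\pi(\mathcal N(E_a))$ lies close to $E_a$, and that within the chart each $\pi(\mathcal N(E_e))$ lies close to its radius. Follow the edges of $G^\sharp$ from $a$ until they first reach $\partial B(0,2)$. We obtain a tripod in $\br B(0,2)$ whose ends are close to the corresponding radii. Hence the cyclic orders agree.
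\end{remark}

\subsection{Rails}
A \emph{segment} of a ribbon is a rectangle formed by consecutive squares in the row of one edge. The next lemma is the only place where the class $\D_s(Y)$ is used.

\begin{lemma}\label{lem:rails}
Let $(R,\varphi,r)$ be tame and let $W\ge1$ be an integer. There is a $1$-Lipschitz function $\sigma$ on $\C$ with $c(W)r\le\sigma\le c_0r$ such that the following hold, where $\mathcal F$ is the family of squares adapted to $\eta\sigma/2$.
\begin{enumerate}
\item[(a)] For each cell $P$, at most $CW^s$ squares of $\mathcal F$ meet $P^*$.
\item[(b)] Each segment of length $n$ contains $W$ disjoint arcs $\alpha$, called \emph{rails}, that join its two ends. Each $\alpha^*$ meets at most $CnW^{s-1}$ squares of $\mathcal F$.
\item[(c)] In $R$, the rails of a segment have distance at least $c(W)$ from each other and from $\partial R$.
\item[(d)] If $z\in\alpha^*$, then $B(z,\sigma(z))$ lies in $R^*$, and it does not meet $\alpha'^*$ for any other rail $\alpha'$ of the segment.
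\end{enumerate}
\end{lemma}

\begin{proof}
For each square cell $P$, choose $\psi_P\in\D_s(Y)$ with values in $[0,1]$ that equals $1$ on the image of the longitudinal midline of $P$. We require that it be supported in the interior of the image of the union of $P$ and its two neighbors. We can choose these functions of finite type. Let $\psi=\max_P\psi_P$.

By (T1) and (T2), each disk $B(z,r(z))$ meets boundedly many of the supports. Hence $\psi\circ\varphi$ has a uniform modulus of continuity, and so does $\psi$ on $B(z,r(z))$ after rescaling by $r(z)$. For the same reason, there are at most $C\tau^{-s}$ dyadic squares $S$ with $\ell(S)\le4r(c_S)$ such that $3S$ meets a given $P^*$ and $\osc_{3S}\psi>\tau$.

Put $\tau=1/(10W)$ and
\[
\sigma(z)=\max\Bigl\{t\le c_0r(z):\osc_{\br B(z,t)}\psi\le\tau\Bigr\}.
\]
This function is $1$-Lipschitz and satisfies the stated bounds. Consider the squares $S\in\mathcal F$ that meet $P^*$. Boundedly many of them have $\sigma(c_S)=c_0r(c_S)$. For each of the others, $\psi$ has oscillation greater than $\tau$ on $\br B(c_S,2\sigma(c_S))$. This disk lies in $3S'$ for a dyadic square $S'$ at bounded distance from $S$. This proves (a).

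On a segment, $\psi\circ\varphi$ equals $0$ on the long sides and $1$ on the midline. For $i=1,\dots,2W$, the level set $\{\psi\circ\varphi=4i\tau\}$ therefore contains a continuum joining the two ends. So the set $\{|\psi\circ\varphi-4i\tau|<\tau\}$ contains an arc $\alpha_i$ that joins the ends and meets them only at its endpoints.

We have $\psi>3\tau$ on these arcs, and the values of $\psi$ on different arcs differ by more than $2\tau$. This gives (c) and (d). It also shows that a square of $\mathcal F$ meets at most one of the sets $\alpha_i^*$. By (a), at least $W$ of the $2W$ arcs satisfy the bound in (b).
\end{proof}

\section{The graphs approximating $X$}\label{sec:X}

We now choose $p$ and $q$ with $\max\{1,\Cdim X\}<q<p<\Cdim\Lambda$, where $\Lambda$ is the original limit set. Let $d$ be an Ahlfors regular metric on $X$, of dimension at most $q$ and diameter $1$, that is quasisymmetrically equivalent to the Euclidean metric.

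The set $X$ is porous in $\C$. Otherwise, it would have a weak tangent containing a disk. The corresponding weak tangent of $(X,d)$ would contain a topological disk, which is impossible because $q<2$.

For $0<t\le1$ and $x\in X$, let $\rho_t(x)$ be the Euclidean diameter of the $d$-ball of radius $t$ about $x$. By quasisymmetry and uniform perfectness, there is a homeomorphism $\omega$ of $[0,\infty)$ such that
\begin{equation}\label{eq:qs}
\frac{|x-y|}{\rho_t(x)}\le\omega\Bigl(\frac{d(x,y)}t\Bigr),\qquad
\frac{d(x,y)}t\le\omega\Bigl(\frac{|x-y|}{\rho_t(x)}\Bigr).
\end{equation}
When these ratios are bounded, $\rho_t(x)$ and $\rho_t(y)$ are comparable. Hence the $1$-Lipschitz function $\widetilde\rho_t(z)=\inf_{x\in X}(\rho_t(x)+|z-x|)$ is comparable to $\rho_t$ on $X$.

Tile $\C$ by the maximal dyadic squares $S$ with $\diam S\le\frac1{100}\min_S\widetilde\rho_t$. Triangulate each square by joining its center to the vertices of the tiling on its boundary. Using porosity, move each vertex slightly, so that a disk of radius $2c\widetilde\rho_t$ about it misses $X$. We obtain a triangulation with angles bounded below and sides comparable to $\widetilde\rho_t$.

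A triangle is \emph{active} if it shares a vertex with a triangle that meets $X$. Let $G_t$ be the dual graph of the active triangles, drawn through the centroids and the midpoints of the sides. Its vertices have valence $2$ or $3$. Let $N_t$ be the union of the active triangles, with the disks of radius $c\widetilde\rho_t$ about the vertices removed. Then $N_t$ is homeomorphic to a ribbon over $G_t$, and it contains $B(x,c'\rho_t(x))$ for each $x\in X$.

An edge $e$ of $G_t$ crosses one side of the triangulation. Let $Q_e\subset N_t$ be the quadrilateral that the two vertex circles cut out of a thin strip about this side. We take the strips of width comparable to $\widetilde\rho_t$, and so thin that the quadrilaterals are disjoint. A \emph{crosscut} of $Q_e$ is an arc in $Q_e$ joining the two vertex circles.

\begin{lemma}\label{lem:cuts}
There are constants $c,C$, independent of $t$ and $\delta$, such that the following hold for all small $\delta$.
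\begin{enumerate}
\item[(a)] The graph $G_{\delta t}$ lies in the interior of $N_t$, and each active triangle for $t$ meets at most $C\delta^{-q}$ of its edges.
\item[(b)] Each $Q_e$ contains $L=\lfloor c/\delta\rfloor$ disjoint crosscuts, each of which crosses $G_{\delta t}$ in at most $W=\lceil C\delta^{1-q}\rceil$ points. These points are not vertices.
\item[(c)] Each edge of $G_{\delta t}$ meets the union of all these crosscuts at most twice.
\end{enumerate}
\end{lemma}

\begin{proof}
Assign to each vertex of $G_{\delta t}$ a nearest point of $X$. By \eqref{eq:qs}, adjacent vertices are assigned points at $d$-distance at most $C\delta t$, and a $d$-ball of radius $\delta t$ receives boundedly many vertices. Also, $\rho_{\delta t}/\rho_t\to0$ uniformly as $\delta\to0$. These facts and Ahlfors regularity give (a).

Give each edge of $G_{\delta t}$ length $1$. By \eqref{eq:qs}, a path in $G_{\delta t}\cap Q_e$ between the two straight sides of $Q_e$ has length at least $h=c/\delta$. Call these sides left and right. The \emph{height} of a point of $G_{\delta t}\cap Q_e$ is its distance from the left side within this set; it may be infinite.

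The total length of $G_{\delta t}\cap Q_e$ is at most $C\delta^{-q}$. So for at least half of the values $y\in(2,h-2)$ there are at most $C\delta^{1-q}$ points of height $y$. After decreasing $c$, we can choose $L$ such values that are more than $1$ apart. We avoid the heights of vertices and the local maxima of the height.

For each chosen $y$, the union of the left side and the points of height at most $y$ is connected. Take a thin neighborhood of it in $Q_e$, cut off transversally at the points of height $y$, and make the neighborhoods thicker as $y$ increases. The frontier of each neighborhood contains a crosscut that separates it from the right side. These crosscuts are disjoint, and they meet the graph only at points of the chosen heights. This proves (b).

An edge containing such a point lies in $Q_e$. On this edge the height varies by at most $1$ and takes each value at most twice. This proves (c).
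\end{proof}

\section{Definition of $f$}\label{sec:f}

For a parameter $\delta$, write $G^k=G_{\delta^k}$. Suppose that we have a tame ribbon over $G^k$. For a vertex $\Delta$ of $G^k$, that is, an active triangle, consider the ball of radius $2$ about $\Delta$ in $G^k$. We denote by $F_k(\Delta)$ the union of the sets $P^*$ over the cells of the vertices and edges of this ball.

\begin{prop}\label{prop:induction}
There are $\delta,c_1\in(0,1)$, $A\ge1$, and tame ribbons $(R_k,\varphi_k,r_k)$ over the graphs $G^k$, $k\ge0$, with their planar cyclic orders, such that:
\begin{enumerate}
\item[(a)] $4L\le n_e\le A$ for all edges;
\item[(b)] $r_0$ is constant and $c_1r_k\le r_{k+1}\le r_k/2$;
\item[(c)] $F_{k+1}(\Delta')\subset F_k(\Delta)$ whenever $\Delta\cap\Delta'\cap X\neq\emptyset$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $L$ and $W$ be as in Lemma \ref{lem:cuts}. We first describe the inductive step and then choose $\delta$ and $A$. It is essential that no constant depends on $A$ or $k$. Dependence on $\delta$ is always displayed. Let $(R,\varphi,r)$ be a tame ribbon over $G^k$ that satisfies (a).

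\textbf{Step 1: drawing $G^{k+1}$ in $R$.} In the row of each edge, choose $L$ segments of length at most $A/L$, separated from each other and from the hexagons by single squares. The closures of the remaining components of $R$ are the \emph{gaps}. A gap is a square, or a hexagon with two or three squares attached. Let $Z$ be the union of the gaps.

The segments correspond to the crosscuts of Lemma \ref{lem:cuts}. The gaps correspond to the disks into which the crosscuts divide $N_{\delta^k}$. In each segment we take as many rails from Lemma \ref{lem:rails} as there are points of $G^{k+1}$ on the crosscut.

The portion of $G^{k+1}$ in each disk has at most $C(\delta)$ vertices and edges. So it has one of $C(\delta)$ types, up to orientation-preserving homeomorphisms of the disk that respect the crosscuts. For each type, fix a polygonal drawing in the gap that is transverse to the sides where it ends. By Lemma \ref{lem:rails}(c), a $C(\delta)$-bi-Lipschitz adjustment near these sides matches the ends of the drawing with the ends of the rails. Disjoint rails have the same order at both ends of a segment. We thus obtain a drawing of $G^{k+1}$ in $R$ with the correct cyclic orders.

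There is $\varepsilon=\varepsilon(\delta)>0$ with the following properties. The drawing has distance at least $\varepsilon$ from $\partial R$. It can be divided into parts so that disjoint parts have distance at least $\varepsilon$. The stars lie in the gaps, inside round disks of radius at least $\varepsilon$ that give charts as in Remark \ref{rem:order}, with angles at least $\varepsilon$. We carry the drawing to $\Sigma$ by $\varphi$.

\textbf{Step 2: the new scale function.} With $\sigma$ from Lemma \ref{lem:rails} and a small number $\kappa_1=\kappa_1(\delta)$, put
\[
r'(z)=\frac\eta2\min\bigl\{\sigma(z),\ \kappa_1r(z)+\dist(z,Z^*)\bigr\}.
\]
This is a scale function, and $c(\delta)r\le r'\le r/2$.

We check \eqref{eq:private} for $r'$. Suppose that $z$ and $z'$ lie over disjoint parts and $|z-z'|\le10\lambda r'(z)$. Then
\[
|z-z'|\le\tfrac1{20}\min\bigl\{\sigma(z),\ \kappa_1r(z)+\dist(z,Z^*)\bigr\}.
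\]
If one of the points lies in $Z^*$, then $\dist(z,Z^*)\le|z-z'|$, and so $|z-z'|\le\kappa_1r(z)$. This contradicts \eqref{eq:sep} if $\kappa_1<\kappa(\varepsilon)$. Otherwise, both points lie over rails. By (T2) these rails are in the same segment, which contradicts Lemma \ref{lem:rails}(d).

Lemma \ref{lem:tame} now gives a tame ribbon $(R',\varphi',r')$. Over the gaps we have $r'\le\kappa_1r$. By \eqref{eq:sep}, \eqref{eq:inside}, and Remark \ref{rem:order}, the new graph has the cyclic orders of $G^{k+1}$ if $\kappa_1(\delta)$ is small.

Each new edge starts at a point where $r'\le\kappa_1r$, and it travels a distance of at least $c(\delta)r$. A piece has diameter at most $Cr'$, and $r'$ at most doubles along it. So the edge has at least $4L$ pieces if $\kappa_1(\delta)$ is small enough.

\textbf{Step 3: nesting.} Take $\kappa_1(\delta)$ small once more, and fix it. By Lemma \ref{lem:rails}(d) and \eqref{eq:inside}, each set $\mathcal N(E)$ lies in $R^*$. By (T2), it lies over the cells that meet $E$ and their neighbors.

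Suppose that $\Delta\cap\Delta'\cap X\ne\emptyset$. For small $\delta$, the ball of radius $2$ about $\Delta'$ in $G^{k+1}$, together with the edges that meet it, lies in the union of $\Delta$ and the quadrilaterals $Q_e$ of the edges at $\Delta$. It is therefore drawn in the rows of these edges and in the gaps at their endpoints. Together with Lemma \ref{lem:tame}(a), this gives (c).

\textbf{Step 4: the lengths.} By Lemma \ref{lem:cuts}(c), an edge of the drawing runs along at most two rails and through at most three gaps. Consider the squares $S$ adapted to $r'$ that meet the preimage of this edge or of its two stars.

If $r'(c_S)=\eta\sigma(c_S)/2$, then $S\in\mathcal F$. By Lemma \ref{lem:rails}(a),(b), there are at most $C(A/L)W^{s-1}+CW^s$ such squares.

Otherwise, $\dist(c_S,Z^*)\le c_0r(c_S)$. By (T2), the square is then within distance $r(c_S)$ of the preimage of one of the three gaps. Also, $\ell(S)\ge c(\delta)r(c_S)$. So there are at most $C(\delta)$ squares of this kind.

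By Lemma \ref{lem:tame}(b), the new lengths satisfy
\[
n'_e\le C\,\frac{W^{s-1}}{L}\,A+C(\delta)\le C_1\delta^{\,1-(q-1)(s-1)}A+C_2(\delta).
\]
The exponent of $\delta$ is positive, because $(q-1)(s-1)=(q-1)/(p-1)<1$. We now fix $\delta$ so small that $C_1\delta^{1-(q-1)(s-1)}\le1/2$. Then $n'_e\le A$, provided that $A\ge2C_2(\delta)$.

To start the induction, carry $G^0$ to $\Sigma$ by any orientation-preserving homeomorphism $\hC\to\Sigma$. Apply Lemma \ref{lem:tame} with a constant scale function $r_0$, so small that the cyclic orders are preserved and $n_e\ge4L$ for all edges. Finally, choose $A\ge2C_2(\delta)$ larger than these finitely many lengths.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Constants may now depend on $\delta$ and $A$. For $x\in X$ and $k\ge0$, choose a vertex $\Delta_k(x)$ of $G^k$ whose triangle contains $x$. The sets $F_k(\Delta_k(x))$ are compact and nested, and they meet $Y$. Each consists of boundedly many sets $P^*$. By (T1), it has diameter at most $Cr_k\le C2^{-k}$. Their intersection is therefore a single point $f(x)\in Y$.

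Let $x\ne y$, and define $k$ by $\delta^{k+1}<d(x,y)\le\delta^k$. We claim that
\begin{equation}\label{eq:final}
c\,r_k(f(x))\le|f(x)-f(y)|\le C\,r_k(f(x)).
\end{equation}
By \eqref{eq:qs}, there is an integer $m$, independent of $x$ and $y$, with the following two properties.

First, $\Delta_{k+m}(x)$ and $\Delta_{k+m}(y)$ cannot be joined in $G^{k+m}$ by fewer than six edges. Thus $f(x)$ and $f(y)$ lie over disjoint cells of $R_{k+m}$. The lower bound follows from (T2) and Proposition \ref{prop:induction}(b).

Second, if $k\ge m$, then the triangles $\Delta_{k-m}(x)$ and $\Delta_{k-m}(y)$ intersect. All triangles around a common vertex are active, so these two have bounded distance in $G^{k-m}$. The upper bound follows from (T1) and Proposition \ref{prop:induction}(a),(b). For $k<m$ the upper bound is trivial. This proves \eqref{eq:final}.

Now let $y'\ne x$ be another point, with corresponding index $k'$. By \eqref{eq:final} and Proposition \ref{prop:induction}(b),
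\[
\frac{|f(x)-f(y)|}{|f(x)-f(y')|}\le C\max\bigl\{2^{k'-k},\,c_1^{\,k-k'}\bigr\}.
\]
The ratio $d(x,y)/d(x,y')$ is comparable to $\delta^{k-k'}$. Hence $f$ is a quasisymmetric embedding of $(X,d)$, and thus of $X$ with the Euclidean metric, into $Y\subset\Lambda$.
\end{proof}

\begin{proof}[Proof of the corollaries]
A quasi-isometric embedding of hyperbolic groups induces a quasisymmetric embedding of their boundaries. Conversely, a quasisymmetric embedding of a uniformly perfect space is a power quasisymmetry, so an embedding of the boundaries extends to a quasi-isometric embedding of the groups \cite{BoS}. If $\Cdim\Lambda_1<\Cdim\Lambda_2$, then $\Lambda_1\ne\hC$, and we may assume that $\Lambda_1\subset\C$. Corollary \ref{cor:groups} therefore follows from Theorem \ref{thm:main} and the monotonicity of conformal dimension.

By \cite[Proposition 5.1]{Bo}, a quasisymmetric embedding into $\hC$ of a planar carpet whose peripheral circles are uniform quasicircles extends to a quasiconformal homeomorphism of $\hC$. This gives Corollary \ref{cor:qc}.

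For each $q\in(1,2)$, Cheeger and Eriksson-Bique \cite{CE} constructed an Ahlfors $q$-regular $q$-Loewner carpet that embeds quasisymmetrically into the plane. Every Ahlfors $q$-regular $q$-Loewner space has conformal dimension $q$; see \cite{MT}. This gives Corollary \ref{cor:loewner}.
\end{proof}

\end{document}
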